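\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Modulated dispersion of low order]{On global well-posedness for the Whitham and Euler equations with modulated dispersion of low order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a sufficiently irregular modulation $w$ prevents wave breaking, for all data, in the Whitham equation and in the fractional KdV equation
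\[
\partial_tu+\dot w\,|D|^{\beta-1}\partial_xu+u\partial_xu=0,\qquad 0<\beta<1 .
\]
If $w$ is a fractional Brownian motion of index $H<\beta/9$, the equation is almost surely globally well-posed in $H^s$ for $s>\frac12+\frac{9H}\beta$. If $H>5\beta/3$, some smooth solutions still break. The global result extends to the three-dimensional Euler equations, perturbed by a linear energy-preserving term of arbitrarily small positive order.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for Burgers' equation with a dispersion which is modulated in time,
\begin{equation}\label{fKdV}
\partial_tu+\dot w\,|D|^{\beta-1}\partial_xu+u\partial_xu=0 .
\end{equation}
Here $u$ is real, $x$ belongs to $\R$ or $\T$, $\beta>0$ is the order of the dispersion, and $w=w(t)$ is a continuous function which need not be differentiable. For $w(t)=t$ this is the fractional Korteweg--de Vries (KdV) equation. We are mostly interested in the range $0<\beta<1$, where the linear term has lower order than the nonlinear one. The main physical example, of order $\beta=\frac12$, is the Whitham equation
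\begin{equation}\label{whitham}
\partial_tu+\dot w\,\Bigl(\frac{\tanh D}{D}\Bigr)^{\frac12}\partial_xu+u\partial_xu=0 .
\end{equation}

Both equations conserve the $L^2$ norm, but the modulation destroys the conservation of the Hamiltonian. If $w$ is a self-similar process of index $H$, then \eqref{fKdV} is invariant in law under $u\mapsto \ell^{\beta/H-1}u(\ell^{\beta/H}t,\ell x)$. The $L^2$ norm is therefore subcritical when $H<2\beta/3$, and one may hope that a rough modulation compensates for a weak dispersion.

\medskip
Let us review what is known. Without modulation, smooth solutions may break: they stay bounded while their slope becomes infinite. Hur \cite{Hur} proved this for the Whitham equation and for $0<\beta<\frac23$, and Saut and Wang \cite{SW} gave simpler arguments. Oh and Pasqualotto \cite{OP} obtained gradient blow-up for all $0<\beta<1$. When $\beta=1$, a translation by $w(t)$ removes the linear term, so that no modulation prevents shocks (see \cite[Chapter 5]{Fl}).

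Modulated dispersion was studied for the Schr\"odinger equation by de Bouard and Debussche \cite{dBD}, with $w$ a Brownian motion. Debussche and Tsutsumi \cite{DT} showed that it prevents blow-up in the one-dimensional mass-critical case; see also \cite{R1}. Chouk and Gubinelli \cite{CG} developed a pathwise theory based on the following notion, due to Catellier and Gubinelli \cite{CaG}. A path $w\in C([0,T];\R^n)$ is \emph{$\rho$-irregular} if there is $\gamma_0>\frac12$ such that
\begin{equation}\label{irr}
\Phi_J(a):=\int_Je^{ia\cdot w(r)}\,dr\quad\text{satisfies}\quad |\Phi_J(a)|\lesssim |J|^{\gamma_0}\jb a^{-\rho}
\end{equation}
for all $a\in\R^n$ and all intervals $J\subset[0,T]$. A fractional Brownian motion of index $H$ is almost surely $\rho$-irregular for every $\rho<\frac1{2H}$ \cite{CaG}. Almost every continuous path, in the sense of prevalence, is $\rho$-irregular for every $\rho$ \cite{GG}.

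Chouk, Gubinelli, Li, Li and Oh \cite{CGLLO} proved that irregular modulations improve the local and global theory of the KdV, Benjamin--Ono and intermediate long wave equations. Unconditional uniqueness was obtained in \cite{GLLO}. Robert \cite{R2} proved local well-posedness of \eqref{fKdV} on $\T$ for every $\beta>1$, under conditions which include $\rho\ge1/(\beta-1)$. In these results the irregularity of $w$ recovers the derivative in the nonlinearity, and the equation becomes semilinear. This is impossible for $\beta<1$, whatever $w$ is (Remark \ref{rem-quasi}). To our knowledge, it was not known whether any modulation prevents wave breaking in that range.

\medskip
Our argument is not restricted to one dimension. We consider
\begin{equation}\label{eq}
\partial_tu+\dot w\cdot Lu+\PP\dive(u\otimes u)=0,\qquad u(0)=u_0,
\end{equation}
on $\R^d$ or $\T^d$, $1\le d\le3$, where $u$ takes values in $\R^d$ and $w$ in $\R^n$. For $d=1$ we set $\PP=\frac12$, which gives Burgers' nonlinearity. For $d\ge2$, $\PP$ is the Leray projector and $u$ is divergence free, which gives the incompressible Euler equations.

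\begin{hypothesis}\label{hyp}
$L$ is the Fourier multiplier by $i\omega$, where $\omega:\R^d\to\R^n$ is odd, continuous, and $C^3$ away from the origin. There is $\beta>0$ such that, with $\kappa=\min(1,\beta)$,
\begin{equation}\label{H1}
|\partial^j\omega(\xi)|\lesssim|\xi|^{\beta-|j|}\qquad\text{for }|\xi|\ge1,\ 1\le|j|\le3,
\end{equation}
and, whenever $\xi_1+\xi_2+\xi_3=0$ and $|\xi_1|\le|\xi_2|\le|\xi_3|$,
\begin{equation}\label{H2}
\jb{\omega(\xi_1)+\omega(\xi_2)+\omega(\xi_3)}\gtrsim|\xi_1|^{\kappa}|\xi_3|^{\beta-\kappa}.
\end{equation}
\end{hypothesis}

\begin{remark}\label{rem-ex}
We check in Section \ref{sec-res} that Hypothesis \ref{hyp} covers:
\begin{enumerate}
\item equation \eqref{fKdV}, for every $\beta>0$ except $\beta=1$;
\item the Whitham equation \eqref{whitham}, with $\beta=\frac12$;
\item for $d\ge2$, $n=d^3$ and $0<\beta<1$, the symbol $\omega(\xi)=|\xi|^{\beta-3}\xi\otimes\xi\otimes\xi$, that is, the system
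\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla \pi=\sum_{j,k,l}\dot w_{jkl}\,|D|^{\beta-3}\partial_j\partial_k\partial_lu,\qquad\dive u=0 .
\end{equation}
\end{enumerate}
\end{remark}

Let $\HH^s$ be the space of real $H^s$ vector fields, divergence free if $d\ge2$. We normalize $w(0)=0$ and set $S(t)=e^{w(t)\cdot L}$, which is an isometry of $\HH^s$. As in \cite{CG}, we call $u\in L^\infty(0,T;\HH^0)$ a solution of \eqref{eq} if $v(t)=S(t)u(t)$ satisfies
\begin{equation}\label{eqv}
v(t)=u_0+\int_0^t\NN_r(v(r))\,dr,\qquad \NN_t(v)=-S(t)\PP\dive\bigl(S(t)^{-1}v\otimes S(t)^{-1}v\bigr).
\end{equation}
The integral converges absolutely in $H^{-3}$. Our main result is the following.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}. Let $T>0$, let $w$ be $\rho$-irregular on $[0,T]$, and suppose that
\begin{equation}\label{cond}
\kappa\rho>\frac{3(d+2)}2,\qquad s>s_\rho:=\frac12+\frac{(d+2)^2}{2\kappa\rho}.
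\end{equation}
Then, for every $u_0\in\HH^s$, equation \eqref{eq} has a solution $u\in C([0,T];\HH^s)$, which is unique in $L^\infty(0,T;\HH^s)$. It conserves the $L^2$ norm and satisfies
\begin{equation}\label{bound}
\sup_{0\le t\le T}\|u(t)\|_{H^s}\le C\|u_0\|_{H^s},
\end{equation}
where $C$ depends on $u_0$ only through an upper bound for $\|u_0\|_{L^2}$. The map $u_0\mapsto u$ is continuous from $\HH^s$ to $C([0,T];\HH^s)$.
\end{theorem}

Under \eqref{cond} we have $s_\rho<1+\frac d2$, so the theorem contains the whole range of the classical local theory. By \eqref{bound}, smooth data give smooth solutions. The size of $w$ plays no role, since $\eps w$ is $\rho$-irregular for every $\eps>0$.

\begin{remark}\label{rem-quasi}
For $\beta<1$ the problem remains quasilinear. On $\T$, the interaction of $e^{ix}$ and $e^{iNx}$ in \eqref{eqv}, integrated over $J$, produces the factor
\[
(N+1)\,\Phi_J\bigl(\omega(N+1)-\omega(N)-\omega(1)\bigr)=N\Phi_J(-\omega(1))+o(N).
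\]
Since $\Phi_J(-\omega(1))\ne0$ for short $J$, a full derivative is lost for every continuous $w$. For $\beta>1$, our condition for \eqref{fKdV} is $\rho>\frac92$. Unlike the condition of \cite{R2}, it does not degenerate as $\beta\to1$.
\end{remark}

The next result shows that the required roughness must increase as $\beta$ decreases.

\begin{theorem}\label{break}
Let $d=n=1$ and $\beta>0$. Assume that $\omega$ is odd, $C^3$ away from the origin, and that $|\xi^j\omega^{(j)}(\xi)|\lesssim|\xi|^\beta$ for $\xi\neq0$ and $0\le j\le3$. Let $w$ be H\"older continuous on $[0,1]$ with exponent $H$, where $\frac{5\beta}3<H\le1$. Let $\phi\in\HH^\infty$ satisfy $-\inf\phi'=\|\phi'\|_{L^\infty}=1$. Then, for all large $m_0$, the smooth solution of \eqref{eq} with datum $m_0\phi$ has a lifespan $T^*\le2/m_0$, and
\[
\sup_{t<T^*}\|u(t)\|_{L^\infty}<\infty,\qquad\lim_{t\to T^*}\inf_x\partial_xu(t,x)=-\infty .
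\]
\end{theorem}

Together with the results of \cite{CaG,GG} quoted above and the H\"older regularity of fractional Brownian motion, the two theorems give the following.

\begin{corollary}\label{cor}
Let $0<\beta<1$, with $\beta=\frac12$ in the case of \eqref{whitham}. If $w$ is a fractional Brownian motion of index $H$, then almost surely:
\begin{enumerate}
\item if $H<\beta/9$, equations \eqref{fKdV} and \eqref{whitham} are globally well-posed in $\HH^s$ for all $s>\frac12+\frac{9H}\beta$;
\item if $H>5\beta/3$, they have smooth solutions which break in finite time;
\item if $H<\beta/15$, the three-dimensional system \eqref{euler} is globally well-posed in $\HH^s$ for all $s>\frac12+\frac{25H}\beta$.
\end{enumerate}
For a prevalent set of continuous paths on $[0,T]$, the three equations are well-posed on all of $[0,T]$, for every $0<\beta<1$ and every $s>\frac12$.
\end{corollary}

\begin{remark}
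We do not determine the exact threshold between (1) and (2), and we do not expect the constants in \eqref{cond} to be optimal. In particular, Theorem \ref{main} does not apply to Brownian motion.
\end{remark}

\begin{remark}
The unperturbed three-dimensional Euler equations are ill-posed in $H^{5/2}$ \cite{BL}, and blow-up from smooth data has been reported in recent preprints; see \cite{ABC}. Global existence is known with high probability under a strong linear It\^o noise \cite{GHV}, and almost surely under a superlinear noise \cite{BMX}. Neither noise conserves the energy. See also \cite{JR} on delayed blow-up under pseudo-transport noise.
\end{remark}

\medskip
We now describe the proof of Theorem \ref{main}. By \eqref{irr} and \eqref{H2}, integration in time gains many derivatives on the lowest of three interacting frequencies. Nonlinear Young integration, as in \cite{CG}, then handles every interaction except the transport of high frequencies by low ones.

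For this last term the energy identity contains no loss of derivatives. However, in order to use the oscillations in that identity, one needs H\"older regularity in time, and the equation provides it for $v$ only in a weaker Sobolev norm. We prove instead that the quadratic quantities $(Mv,v)_{H^s}$, with $M$ a pseudo-differential operator of order zero, are H\"older continuous with no loss. Their time derivative contains two terms of order one, whose principal parts cancel (Lemma \ref{comm}). This is the cancellation between two high-low terms used for modified energies by Molinet, Pilod and Vento \cite{MPV}; see also \cite{HITW}.

The cancellation costs one derivative of the symbol of $M$. We recover it by smoothing the symbol at a scale which depends on the time increment. This device comes from the theory of unbounded rough drivers of Bailleul and Gubinelli \cite{BG} and Deya, Gubinelli, Hofmanov\'a and Tindel \cite{DGHT}, where it is applied to test functions. The resulting estimate (Proposition \ref{lin}) involves the transporting field only through norms controlled by the conserved $L^2$ norm.

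Section 2 fixes the notation and collects preliminary lemmas. Section 3 contains the bilinear and commutator estimates. They are applied to one solution in Section 4 and to a difference of solutions in Section 5. Theorems \ref{main} and \ref{break} are proved in Sections 6 and 7.

\section{Notation, function spaces and preliminary lemmas}

\subsection{Notation}
We write $\jb\xi=(1+|\xi|^2)^{1/2}$, $f(x)=\int e^{ix\cdot\xi}\hat f(\xi)\,d\xi$, $(f,g)=\int\hat f\cdot\overline{\hat g}\,d\xi$ and $\|f\|_{H^\sigma}=\|\jb\xi^\sigma\hat f\|_{L^2}$. On $\T^d$, integrals in frequency are sums over $\mathbb Z^d$, but symbols are always defined on $\R^d$. The dot product is bilinear, and $(e_\ell)$ is the canonical basis of $\R^d$. The letters $I,J$ denote closed subintervals of $[0,T]$ of length at most $1$.

The assumptions of Theorem \ref{main} are in force until the end of Section 6. By \eqref{cond}, we can choose $p\in(1+\frac d2,3)$ close to $1+\frac d2$, and then $\theta$, so that
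\[
\frac p{\kappa\rho}<\theta<\frac13,\qquad s\ge\frac12+2\theta p .
\]
We set $\gamma=1-\frac p{\kappa\rho}$ and $\lambda=\theta p$. Then $\jb\xi^{1-p}\in L^2$ and
\begin{equation}\label{par}
\gamma+\theta>1,\qquad\gamma>2\theta,\qquad\lambda\le\min(1,p-1),\qquad\delta:=p-3\lambda>0 .
\end{equation}
Implicit constants may depend on these parameters, on the Sobolev exponents, and on $\omega$, $w$ and $T$.

\subsection{Function spaces and symbols}
For a Banach space $X$, the norm of $C^\theta_IX$ is the sum of the supremum norm and the $\theta$-H\"older seminorm on $I$. By interpolation,
\begin{equation}\label{interp}
\|f\|_{C^\theta_IH^{\sigma-\lambda}}\lesssim\|f\|_{L^\infty_IH^\sigma}+\|\partial_tf\|_{L^\infty_IH^{\sigma-p}} .
\end{equation}

A \emph{weight} is a smooth function $\mu>0$ on $\R^d$ such that $|\partial^j\log\mu(\xi)|\le C_\mu\jb\xi^{-|j|}$ for $|j|=1,2$. Our estimates will depend on $\mu$ only through $C_\mu$.

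For $k\in\{1,2\}$, a frequency $\eta$ and a function $b\in C^k(\R^d;\mathbb C^{d\times d})$, we define
\[
\|b\|_{k,\eta}=\sum_{|j|\le k}\jb\eta^{k-|j|}\bigl\|\jb\xi^{|j|}\partial^jb\bigr\|_{L^\infty}.
\]

\begin{lemma}\label{smooth}
If $\|b\|_{1,\eta}\le1$ and $\eps>0$, there is $b_\eps$ such that $\|b-b_\eps\|_{L^\infty}\lesssim\eps$ and $\|b_\eps\|_{2,\eta}\lesssim\eps^{-1}$, uniformly in $\eta$.
\end{lemma}

\begin{proof}
If $\eps\ge\jb\eta^{-1}$, take $b_\eps=0$. Otherwise, let $(\phi_N)_{N\ge1}$ be a smooth dyadic partition of unity, and let $\varphi_h$ be a standard mollifier supported in $|\xi|\le h/4$. Set $b_\eps=\sum_N\varphi_{\eps N}*(\phi_Nb)$. The term of index $N$ is supported in $\jb\xi\sim N$. Since $|\phi_Nb|\le\jb\eta^{-1}$ and $|\nabla(\phi_Nb)|\lesssim N^{-1}$, we obtain
\[
|b-b_\eps|\lesssim\eps,\qquad|b_\eps|\lesssim\jb\eta^{-1},\qquad\jb\xi|\nabla b_\eps|\lesssim1,\qquad\jb\xi^2|\nabla^2b_\eps|\lesssim\eps^{-1}.
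\]
The claim follows because $\jb\eta\le\eps^{-1}$.
\end{proof}

\subsection{The resonance function}\label{sec-res}
We first justify Remark \ref{rem-ex}. Condition \eqref{H1} is clear in each case. For $0<a\le b$,
\[
(a+b)^\beta-a^\beta-b^\beta=\beta(\beta-1)\int_0^a\!\!\int_0^b(x+y)^{\beta-2}\,dy\,dx .
\]
Keeping only $y\le a$ if $\beta<1$, and $y\ge b/2$ if $\beta>1$, we get \eqref{H2} in case (1). Case (2) follows, since the two symbols of order $\frac12$ differ by a bounded function.

In case (3), we may assume by homogeneity that $|\xi_3|=1$, and we show that $|\sum\omega(\xi_j)|\gtrsim|\xi_1|^\beta$. For small $\xi_1$ this holds because $|\omega(\xi_2)+\omega(\xi_3)|\lesssim|\xi_1|$. By compactness, it remains to see that the sum does not vanish when $\xi_1\ne0$. For collinear vectors this is the computation above. Otherwise the projections $y_2,y_3$ of $\xi_1$ on $\xi_2^\perp,\xi_3^\perp$ are nonzero, and the scalar product of the sum with $\xi_1\otimes y_2\otimes y_3$ equals $|\xi_1|^{\beta-1}|y_2|^2|y_3|^2>0$.

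\smallskip
Define $\Omega(\xi,\zeta)=\omega(\xi)-\omega(\zeta)-\omega(\xi-\zeta)$. As $\omega$ is odd,
\begin{equation}\label{sym}
\Omega(\xi-\zeta,-\zeta)=-\Omega(\xi,\zeta).
\end{equation}

\begin{lemma}\label{osc}
For all $\xi,\zeta$,
\begin{equation}\label{osc1}
|\Phi_J(\Omega(\xi,\zeta))|\lesssim|J|^\gamma\min\bigl(\jb\xi,\jb\zeta,\jb{\xi-\zeta}\bigr)^{-2p}.
\end{equation}
If $|\xi|\ge4\jb\zeta$ and $|j|\le2$, then
\begin{equation}\label{osc2}
\bigl|\partial_\xi^j\,\Phi_J(\Omega(\xi,\zeta))\bigr|\lesssim|J|^\gamma\jb\zeta^{|j|-2p}|\xi|^{-|j|}.
\end{equation}
\end{lemma}

\begin{proof}
Interpolating between $|\Phi_J(a)|\le|J|$ and $|\Phi_J(a)|\lesssim|J|^{1/2}\jb a^{-\rho}$ gives
\begin{equation}\label{Phi}
|\partial^j\Phi_J(a)|\lesssim|J|^\gamma\jb a^{-2p/\kappa}
\end{equation}
for $j=0$. Choose a Schwartz function $\Psi$ such that $\int\Psi(a)e^{-ia\cdot y}da=1$ for all $y\in w([0,T])$. Then $\Phi_J=\Psi*\Phi_J$, and \eqref{Phi} follows for every $j$.

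Set $Z=\jb{\Omega(\xi,\zeta)}^{1/\kappa}$. By \eqref{H2}, $Z$ dominates the minimum in \eqref{osc1}, which proves that estimate. If $|\xi|\ge4\jb\zeta$, then \eqref{H1}, the mean value theorem and \eqref{H2} give
\[
|\xi|^{|j|}|\partial_\xi^j\Omega|\lesssim|\zeta||\xi|^{\beta-1}\lesssim Z,\qquad|j|=1,2 .
\]
By the chain rule, the left side of \eqref{osc2} is $\lesssim|J|^\gamma Z^{|j|-2p}|\xi|^{-|j|}$. We conclude since $Z\gtrsim\jb\zeta$ and $2p>2$.
\end{proof}

\subsection{Young integrals}
We use the following elementary form of the sewing lemma \cite{Gu}.

\begin{lemma}\label{sew}
Let $\Gamma:I\times I\to\mathbb C$ be bounded, continuous in its first variable and measurable in the second. Set $\Gamma_J(\tau)=\int_J\Gamma(\tau,r)\,dr$. If $\|\Gamma_J\|_{C^\theta_I}\le K|J|^\gamma$ for all $J\subset I$, then
\[
\Bigl|\int_J\Gamma(r,r)\,dr\Bigr|\lesssim K|J|^\gamma\qquad\text{for all }J\subset I .
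\]
\end{lemma}

\begin{proof}
Cut $J$ into $2^k$ equal intervals $J'$, and let $\Sigma_k=\sum_{J'}\Gamma_{J'}(\min J')$. Then $|\Sigma_0|\le K|J|^\gamma$ and $|\Sigma_{k+1}-\Sigma_k|\le2^kK(2^{-k}|J|)^{\gamma+\theta}$, which is summable by \eqref{par}. By dominated convergence, $\Sigma_k$ tends to the integral.
\end{proof}

\section{Multilinear estimates}

\subsection{Bilinear estimates}
In Fourier variables,
\[
\widehat{\NN_t(v)}(\xi)=\frac12\int e^{iw(t)\cdot\Omega(\xi,\zeta)}q_\xi\bigl(\hat v(\zeta),\hat v(\xi-\zeta)\bigr)d\zeta,
\]
where $q_\xi(y,z)=-i\PP(\xi)\bigl((y\cdot\xi)z+(z\cdot\xi)y\bigr)$. If $d\ge2$, $\xi\ne0$ and $z\cdot(\xi-\zeta)=0$, then
\begin{equation}\label{q}
q_\xi(y,z)=q_{\xi,\zeta}(y,z):=-i(y\cdot\xi)z+i(z\cdot\zeta)\bigl(\Id-2\PP(\xi)\bigr)y .
\end{equation}
For $d=1$ this identity holds for all $y,z$, since $\PP=\frac12$.

We use a paraproduct decomposition \cite{Bo}. Let $\chi(\xi,\zeta)=\psi(|\xi|/\jb\zeta)$, where $\psi$ is real and smooth, vanishes on $[0,8]$ and equals $1$ on $[16,\infty)$. Let $\chi_0(\xi,\zeta)=1-\chi(\xi,\zeta)-\chi(\xi,\xi-\zeta)$, and define
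\begin{align*}
\widehat{\Pi_t(f,g)}(\xi)&=\int e^{iw(t)\cdot\Omega(\xi,\zeta)}\chi(\xi,\zeta)\,q_{\xi,\zeta}\bigl(\hat f(\zeta),\hat g(\xi-\zeta)\bigr)d\zeta,\\
\widehat{R_t(f,g)}(\xi)&=\frac12\int e^{iw(t)\cdot\Omega(\xi,\zeta)}\chi_0(\xi,\zeta)\,q_\xi\bigl(\hat f(\zeta),\hat g(\xi-\zeta)\bigr)d\zeta .
\end{align*}
The operator $R_t$ is symmetric, and \eqref{q} gives
\begin{equation}\label{dec}
\NN_t(v)=\Pi_t(v,v)+R_t(v,v),\qquad v\in\HH^0 .
\end{equation}

\begin{proposition}\label{bil}
We have
\begin{align}
\|\Pi_t(f,g)\|_{H^{\sigma_1+\sigma_2-p}}&\lesssim\|f\|_{H^{\sigma_1}}\|g\|_{H^{\sigma_2}}&&\text{if }\sigma_1\le0,\label{P0}\\
\|R_t(f,g)\|_{H^{\sigma_1+\sigma_2-p}}&\lesssim\|f\|_{H^{\sigma_1}}\|g\|_{H^{\sigma_2}}&&\text{if }\sigma_1+\sigma_2\ge0.\label{R0}
\end{align}
Moreover, if $J\subset I$, $\sigma\in\R$ and $\sigma_1+\sigma_2\ge0$, then
\begin{align}
\Bigl\|\int_J\Pi_r(f(r),g(r))\,dr\Bigr\|_{H^{\sigma-1}}&\lesssim|J|^\gamma\|f\|_{C^\theta_IH^{-1-p}}\|g\|_{C^\theta_IH^\sigma},\label{P1}\\
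\Bigl\|\int_JR_r(f(r),g(r))\,dr\Bigr\|_{H^{\sigma_1+\sigma_2+p}}&\lesssim|J|^\gamma\|f\|_{C^\theta_IH^{\sigma_1}}\|g\|_{C^\theta_IH^{\sigma_2}}.\label{R1}
\end{align}
\end{proposition}

\begin{proof}
Both symbols are $O(|\xi|)$. On the support of $\chi$ we have $\jb\zeta\lesssim\jb\xi\sim\jb{\xi-\zeta}$. Hence, for $\sigma_1\le0$,
\[
\jb\xi^{\sigma_1+\sigma_2+1-p}\lesssim\jb\zeta^{1-p}\jb\zeta^{\sigma_1}\jb{\xi-\zeta}^{\sigma_2}.
\]
Since $\jb\zeta^{1-p}\in L^2$, Young's convolution inequality gives \eqref{P0}. On the support of $\chi_0$ we have $\jb\xi\lesssim\jb\zeta\sim\jb{\xi-\zeta}$. The Cauchy--Schwarz inequality then yields
\[
|\widehat{R_t(f,g)}(\xi)|\lesssim\jb\xi^{1-\sigma_1-\sigma_2}\|f\|_{H^{\sigma_1}}\|g\|_{H^{\sigma_2}},
\]
and \eqref{R0} follows.

If $f,g$ do not depend on time, integration over $J$ replaces the exponential by $\Phi_J(\Omega)$. By \eqref{osc1}, we gain $|J|^\gamma\jb\zeta^{-2p}$ for $\Pi$ and $|J|^\gamma\jb\xi^{-2p}$ for $R$. The same arguments give \eqref{P1} and \eqref{R1} in this case. For general $f,g$, we apply Lemma \ref{sew} to $\Gamma(\tau,r)=(\Pi_r(f(\tau),g(\tau)),\phi)$ with $\phi\in H^\infty$, do the same for $R$, and conclude by duality.
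\end{proof}

By \eqref{dec}, \eqref{P0}, \eqref{R0} and \eqref{interp}, every solution $v\in L^\infty_I\HH^\sigma$ of \eqref{eqv}, with $\sigma\ge0$, satisfies
\begin{equation}\label{time}
\|v\|_{C^\theta_IH^{\sigma-\lambda}}\lesssim\bigl(1+\|v\|_{L^\infty_IL^2}\bigr)\|v\|_{L^\infty_IH^\sigma}.
\end{equation}

\subsection{A commutator estimate}
Let $\mu$ be a weight. The Fourier transform of $\Pi^\mu_t(v,F):=\mu(D)\Pi_t(v,\mu(D)^{-1}F)$ is
\begin{equation}\label{Pmu}
\sum_{\ell=1}^d\int e^{iw(t)\cdot\Omega(\xi,\zeta)}\hat v_\ell(\zeta)\,a_\ell(\xi,\zeta)\hat F(\xi-\zeta)\,d\zeta,
\end{equation}
where $a_\ell$ is the matrix
\[
a_\ell(\xi,\zeta)=i\chi(\xi,\zeta)\frac{\mu(\xi)}{\mu(\xi-\zeta)}\Bigl(-(\xi\cdot e_\ell)\Id+\bigl(\Id-2\PP(\xi)\bigr)e_\ell\,\zeta^{\mathsf T}\Bigr).
\]
On the support of $\chi$, the ratio of weights is $1+O(|\zeta|/|\xi|)$ and its gradient in $\xi$ is $O(|\zeta|/|\xi|^2)$. In particular, $\Pi_t^\mu$ also satisfies \eqref{P0}.

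Given a frequency $\eta$ and a matrix symbol $b$, we set
\begin{equation}\label{c}
\begin{split}
c_{\ell,\zeta}(r,\xi)={}&e^{iw(r)\cdot\Omega(\xi-\eta,\zeta)}\,b(\xi)\,a_\ell(\xi-\eta,\zeta)\\
&+e^{iw(r)\cdot\Omega(\xi,\zeta)}\,a_\ell(\xi-\zeta,-\zeta)^*\,b(\xi-\zeta).
\end{split}
\end{equation}
Each of the two terms has order one in $\xi$. After integration in time, their sum has order zero and decays in $\zeta$.

\begin{lemma}\label{comm}
Uniformly in $\eta$, $\zeta$ and $J$,
\[
\Bigl\|\int_Jc_{\ell,\zeta}(r,\cdot)\,dr\Bigr\|_{1,\eta+\zeta}\lesssim|J|^\gamma\jb\zeta^{2-2p}\|b\|_{2,\eta}.
\]
\end{lemma}

\begin{proof}
Write $K=\jb\zeta$, $Y=\jb\eta$ and $\eps=|J|^\gamma K^{-2p}$. We may assume $\|b\|_{2,\eta}=1$, so that
\[
|\partial^jb(\xi)|\le Y^{|j|-2}\jb\xi^{-|j|},\qquad|j|\le2 .
\]
Let $h(\xi)=i\Phi_J(\Omega(\xi,\zeta))\chi(\xi,\zeta)\,\xi\cdot e_\ell$, and define $m_1,m_2$ by
\begin{align*}
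\Phi_J(\Omega(\xi,\zeta))\,a_\ell(\xi,\zeta)&=-h(\xi)\Id+m_1(\xi),\\
\Phi_J(\Omega(\xi,\zeta))\,a_\ell(\xi-\zeta,-\zeta)^*&=h(\xi)\Id+m_2(\xi).
\end{align*}
These three functions are supported in $|\xi|\ge7K$. By \eqref{osc2}, the bounds on the ratio of weights, and the mean value theorem applied to $\chi(\xi,\zeta)\,\xi\cdot e_\ell$,
\begin{align*}
|\partial^jh(\xi)|&\lesssim\eps K^{|j|}\jb\xi^{1-|j|},&&|j|\le2,\\
|\partial^jm_1(\xi)|+|\partial^jm_2(\xi)|&\lesssim\eps K^{1+|j|}\jb\xi^{-|j|},&&|j|\le1 .
\end{align*}
Since $h$ is scalar, it commutes with $b$. Thus $\tilde b:=\int_Jc_{\ell,\zeta}\,dr$ equals
\begin{equation}\label{four}
b(\xi)\bigl(h(\xi)-h(\xi-\eta)\bigr)+h(\xi)\bigl(b(\xi-\zeta)-b(\xi)\bigr)+b(\xi)m_1(\xi-\eta)+m_2(\xi)b(\xi-\zeta).
\end{equation}
For $|j|\le1$ we have
\[
\bigl|\partial^j\bigl(h(\xi)-h(\xi-\eta)\bigr)\bigr|+|\partial^jm_1(\xi-\eta)|\lesssim\eps K^{1+|j|}Y\jb\xi^{-|j|}.
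\]
For the difference of $h$ this is the mean value theorem, except when $|j|=1$ and $|\eta|\ge\jb\xi/2$, where we bound the two gradients separately. For $m_1$ we use $\jb\xi\lesssim Y\jb{\xi-\eta}$. Also, for $|\xi|\ge7K$ and $|j|\le1$,
\[
\bigl|\partial^j\bigl(b(\xi-\zeta)-b(\xi)\bigr)\bigr|\lesssim KY^{|j|-1}\jb\xi^{-1-|j|},\qquad|\partial^jb(\xi-\zeta)|\lesssim Y^{|j|-2}\jb\xi^{-|j|}.
\]
Inserting these bounds in \eqref{four}, we find $|\tilde b|\lesssim\eps KY^{-1}$ and $\jb\xi|\nabla\tilde b|\lesssim\eps K^2$. As $\jb{\eta+\zeta}\lesssim KY$, it follows that $\|\tilde b\|_{1,\eta+\zeta}\lesssim\eps K^2$.
\end{proof}

\section{Estimates for a smooth solution}

\subsection{Energy estimate}
The main step concerns a linear equation.

\begin{proposition}\label{lin}
Let $\mu$ be a weight, $I=[t_0,t_1]$ and $A\ge1$. Let $v\in C(I;L^2)$ be real, with
\[
\|v\|_{L^\infty_IL^2}+\|v\|_{C^\theta_IH^{-\lambda}}\le A .
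\]
Assume that $f,g\in L^\infty_IH^{-4}$ satisfy $\partial_tf=\Pi_t(v,f)+g$, and that
\begin{equation}\label{G}
\Bigl\|\mu(D)\int_Jg(r)\,dr\Bigr\|_{H^\lambda}\le G|J|^\gamma\qquad\text{for all }J\subset I .
\end{equation}
There are $c_0,C>0$, depending on $\mu$ only through $C_\mu$, such that if $A^2|I|^\gamma\le c_0$, then
\begin{equation}\label{linest}
\sup_{t\in I}\|\mu(D)f(t)\|_{L^2}\le2\|\mu(D)f(t_0)\|_{L^2}+CA|I|^{\gamma/2}G .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{P0}, $f$ is Lipschitz in time with values in $H^{-4-p}$. Fix $k$ large in terms of $C_\mu$. The functions $\mu(\xi)\jb{\eps\xi}^{-k}$, $0<\eps\le1$, are weights with a uniform constant. They satisfy \eqref{G}, and they increase to $\mu$ as $\eps\to0$. By monotone convergence, it is enough to treat these weights. We may therefore assume that $F=\mu(D)f$ is Lipschitz and $\tilde g=\mu(D)g$ is bounded, with values in $H^p$. We have
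\[
\partial_tF=\Pi_t^\mu(v,F)+\tilde g .
\]

For a frequency $\eta$ and a matrix symbol $b$, define $M$ by $\widehat{MF}(\xi)=b(\xi)\hat F(\xi-\eta)$, and set $W_t(\eta,b)=(MF(t),F(t))$. Let
\[
E=\sup_{t\in I}\|F(t)\|_{L^2}^2,\qquad\Theta=\sup_\eta\ \sup_{\|b\|_{2,\eta}\le1}\ \sup_{t\ne t'}\frac{|W_t(\eta,b)-W_{t'}(\eta,b)|}{|t-t'|^\gamma}.
\]
Both quantities are finite, because $F$ is Lipschitz in $L^2$. We claim that
\begin{equation}\label{claim}
\Theta\lesssim A^2(E+G^2).
\end{equation}
Taking $\eta=0$ and $b=\Id$ gives $E\le\|F(t_0)\|_{L^2}^2+C|I|^\gamma\Theta$. Hence \eqref{claim} implies \eqref{linest} if $c_0$ is small.

\medskip
\noindent\textit{Symbols with one derivative.}
Let $\|b\|_{1,\eta}\le1$. By Lemma \ref{smooth}, for every $\eps>0$,
\[
|W_t(\eta,b)-W_{t'}(\eta,b)|\lesssim\eps E+\eps^{-1}\Theta|t-t'|^\gamma .
\]
We optimize in $\eps$ and recall that $\gamma/2>\theta$. This gives, for all $\eta$ and $b$,
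\begin{equation}\label{W1}
\|W(\eta,b)\|_{C^\theta_I}\lesssim\bigl(E+\sqrt{E\Theta}\bigr)\|b\|_{1,\eta}.
\end{equation}

\medskip
\noindent\textit{The time derivative of $W$.}
Now let $\|b\|_{2,\eta}\le1$. For almost every $r$ we have $\frac d{dr}W_r(\eta,b)=\Gamma^1(r,r)+\Gamma^2(r,r)$, where
\begin{align*}
\Gamma^1(\tau,r)&=\bigl(M\Pi_r^\mu(v(\tau),F(\tau)),F(\tau)\bigr)+\bigl(MF(\tau),\Pi_r^\mu(v(\tau),F(\tau))\bigr),\\
\Gamma^2(\tau,r)&=(M\tilde g(r),F(\tau))+(MF(\tau),\tilde g(r)).
\end{align*}
These functions are bounded and continuous in $\tau$, by \eqref{P0}.

\medskip
\noindent\textit{Estimate for $\Gamma^1$.}
Insert \eqref{Pmu} in the definition of $\Gamma^1$. The integrals converge absolutely, since $F(\tau)\in H^p$. In the second term, change $(\xi,\zeta)$ into $(\xi-\zeta,-\zeta)$, and use \eqref{sym} and $\overline{\hat v(-\zeta)}=\hat v(\zeta)$. The symbol \eqref{c} appears, and integration in $r$ gives
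\[
\Gamma^1_J(\tau)=\sum_\ell\int\hat v_\ell(\tau,\zeta)\,W_\tau\Bigl(\eta+\zeta,\int_Jc_{\ell,\zeta}(r,\cdot)\,dr\Bigr)d\zeta .
\]
By Lemma \ref{comm} and \eqref{W1},
\[
\|\Gamma^1_J\|_{C^\theta_I}\lesssim|J|^\gamma\bigl(E+\sqrt{E\Theta}\bigr)\bigl\|\jb\zeta^{2-2p}\hat v\bigr\|_{C^\theta_IL^1_\zeta}.
\]
The last norm is $\lesssim\|v\|_{C^\theta_IH^{1-p}}\le A$, because $\jb\zeta^{1-p}\in L^2$ and $\lambda\le p-1$.

\medskip
\noindent\textit{Estimate for $\Gamma^2$.}
For $J=[t,t']\subset I$, let $X=F(t')-F(t)-\int_J\tilde g$. By \eqref{G} and \eqref{P0},
\[
\|X\|_{L^2}\le2\sqrt E+G,\qquad\|X\|_{H^{-p}}\lesssim A\sqrt E\,|J| .
\]
Interpolating, and using \eqref{G} again, we obtain $\|F\|_{C^\theta_IH^{-\lambda}}\lesssim A(\sqrt E+G)$. The norm of $M$ on $H^{\pm\lambda}$ is $\lesssim\jb\eta^\lambda\|b\|_{L^\infty}\le1$. Therefore
\[
\|\Gamma^2_J\|_{C^\theta_I}\lesssim|J|^\gamma AG\bigl(\sqrt E+G\bigr).
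\]

We now apply Lemma \ref{sew} to $\Gamma^1+\Gamma^2$, and take the supremum over $\eta$, $b$ and $J$. We get
\[
\Theta\lesssim A\bigl(E+G^2+\sqrt{E\Theta}\bigr).
\]
Since $\Theta$ is finite, this proves \eqref{claim}.
\end{proof}

\subsection{A priori estimate}
For $N\ge1$ we set
\[
\mu_N(\xi)=\jb\xi^{s+\delta}\bigl(N+\jb\xi\bigr)^{-\delta},
\]
with $\delta$ as in \eqref{par}. These are weights with a constant independent of $N$. They will control the high frequencies of the solution.

\begin{proposition}\label{apriori}
Let $T'\le T$, and let $v\in C([0,T'];\HH^\infty)$ solve \eqref{eqv}. Then, for every $\sigma\ge2\lambda$, $N\ge1$ and $t\le T'$,
\begin{align}
\|v(t)\|_{H^\sigma}&\le C\|u_0\|_{H^\sigma},\label{ap1}\\
\|\mu_N(D)v(t)\|_{L^2}&\le C\bigl(\|\mu_N(D)u_0\|_{L^2}+N^{-\delta}\|u_0\|_{H^s}\bigr).\label{ap2}
\end{align}
The constant is independent of $T'$ and $N$, and depends on $u_0$ only through an upper bound for $\|u_0\|_{L^2}$.
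\end{proposition}

\begin{proof}
Since $(\NN_t(v),v)=-(\PP\dive(u\otimes u),u)=0$, the $L^2$ norm is conserved. Let $A_0\ge1+\|u_0\|_{L^2}$ and $I=[t_0,t_1]\subset[0,T']$. By \eqref{time}, the assumption on $v$ in Proposition \ref{lin} holds with $A\sim A_0^2$. By \eqref{dec}, we can take $f=v$ and $g=R_t(v,v)$. We use \eqref{R1} with $(\sigma_1,\sigma_2)=(-\lambda,\sigma-\lambda)$, and then \eqref{time}, to get
\begin{equation}\label{source}
\Bigl\|\int_Jg\,dr\Bigr\|_{H^{\sigma+\delta+\lambda}}\lesssim|J|^\gamma A_0^3\|v\|_{L^\infty_IH^\sigma}.
\end{equation}
For $|I|$ small in terms of $A_0$, Proposition \ref{lin} with $\mu=\jb\xi^\sigma$ gives
\[
\|v\|_{L^\infty_IH^\sigma}\le2\|v(t_0)\|_{H^\sigma}+CA_0^5|I|^{\gamma/2}\|v\|_{L^\infty_IH^\sigma}.
\]
Hence there is $\tau_0=\tau_0(A_0,\sigma)>0$ such that $\|v\|_{L^\infty_IH^\sigma}\le4\|v(t_0)\|_{H^\sigma}$ whenever $|I|\le\tau_0$. Iterating at most $1+T/\tau_0$ times proves \eqref{ap1}.

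Next, $\mu_N\le N^{-\delta}\jb\xi^{s+\delta}$. By \eqref{source} and \eqref{ap1} with $\sigma=s$, condition \eqref{G} holds for $\mu_N$ with $G=C(A_0)N^{-\delta}\|u_0\|_{H^s}$. Iterating \eqref{linest} gives \eqref{ap2}.
\end{proof}

\section{Estimates for the difference of two solutions}

The equation for a difference contains a term in which the derivative falls on one of the solutions. We therefore work in a weaker norm.

\begin{proposition}\label{diff}
Let $v_1,v_2\in L^\infty(0,T;\HH^s)$ be two solutions of \eqref{eqv}, possibly with different data, whose norms in this space are at most $K$. Then
\[
\sup_{0\le t\le T}\|v_1(t)-v_2(t)\|_{H^{-1/2}}\le C(K)\|v_1(0)-v_2(0)\|_{H^{-1/2}} .
\]
\end{proposition}

\begin{proof}
Constants in this proof depend on $K$. By \eqref{time}, $v_1$ and $v_2$ are bounded in $C^\theta_IH^{s-\lambda}$. In particular they are continuous in $L^2$. The difference $z=v_1-v_2$ solves
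\[
\partial_tz=\Pi_t(v_1,z)+g,\qquad g=\Pi_t(z,v_2)+R_t(z,v_1+v_2).
\]
As $s\ge\frac12$, estimates \eqref{P0} and \eqref{R0} bound the three terms in $H^{-1/2-p}$ by $C\|z\|_{H^{-1/2}}$. By \eqref{interp},
\[
\|z\|_{C^\theta_IH^{-1/2-\lambda}}\lesssim\|z\|_{L^\infty_IH^{-1/2}} .
\]
We apply \eqref{P1} with $\sigma=s-\lambda$, and \eqref{R1} with $(\sigma_1,\sigma_2)=(-\frac12-\lambda,s-\lambda)$. The condition $s\ge\frac12+2\lambda$ ensures both that $\sigma-1\ge-\frac12+\lambda$ and that $\sigma_1+\sigma_2\ge0$. Hence
\[
\Bigl\|\int_Jg\,dr\Bigr\|_{H^{-1/2+\lambda}}\lesssim|J|^\gamma\|z\|_{L^\infty_IH^{-1/2}} .
\]
Proposition \ref{lin} with $\mu=\jb\xi^{-1/2}$ now gives $\|z\|_{L^\infty_IH^{-1/2}}\le4\|z(t_0)\|_{H^{-1/2}}$, provided that $|I|$ is small in terms of $K$. The result follows by iteration.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Uniqueness}
Uniqueness in $L^\infty(0,T;\HH^s)$ is contained in Proposition \ref{diff}.

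\subsection{Smooth solutions}\label{sec-loc}
The operator $S(t)$ is an isometry of every $\HH^k$, and it is strongly continuous in $t$. The usual energy inequalities for the Burgers and Euler equations therefore hold for $\NN_t$: for integers $k\ge3$,
\begin{align*}
|(\NN_t(v),v)_{H^k}|&\lesssim\|v\|_{H^3}\|v\|_{H^k}^2,\\
|(\NN_t(v)-\NN_t(v'),v-v')|&\lesssim\bigl(\|v\|_{H^3}+\|v'\|_{H^3}\bigr)\|v-v'\|_{L^2}^2 .
\end{align*}
The classical construction by regularization \cite[Chapter 3]{MB} thus applies to \eqref{eqv}. Every $u_0\in\HH^\infty$ gives rise to a unique maximal smooth solution $v$, which is $C^1$ in time with values in $\HH^\infty$, and which continues as long as its $H^3$ norm stays bounded. So far we have only used that $w$ is continuous and that $\omega$ is real and odd.

Under the assumptions of Theorem \ref{main}, estimate \eqref{ap1} with $\sigma=3$ shows that this solution exists on all of $[0,T]$.

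\subsection{Existence in $\HH^s$}
Let $u_0\in\HH^s$, and choose $u_0^k\in\HH^\infty$ converging to $u_0$ in $H^s$. By \eqref{ap1}, the corresponding solutions $v^k$ are bounded in $C([0,T];H^s)$. For every $f$ and $N\ge1$,
\[
\|f\|_{H^s}\lesssim N^{s+\frac12}\|f\|_{H^{-1/2}}+\|\mu_N(D)f\|_{L^2}.
\]
Proposition \ref{diff} and \eqref{ap2} then give
\begin{equation}\label{cauchy}
\sup_{t\le T}\|v^k(t)-v^l(t)\|_{H^s}\lesssim N^{s+\frac12}\|u_0^k-u_0^l\|_{H^{-1/2}}+\sup_j\|\mu_N(D)u_0^j\|_{L^2}+N^{-\delta},
\end{equation}
with a constant depending on $\sup_j\|u_0^j\|_{H^s}$. The sequence $(u_0^j)$ is relatively compact in $H^s$, so the last two terms tend to $0$ as $N\to\infty$. Hence $(v^k)$ is a Cauchy sequence in $C([0,T];\HH^s)$. By \eqref{P0} and \eqref{R0}, its limit $v$ solves \eqref{eqv}. The conservation of the $L^2$ norm and the estimates \eqref{bound} and \eqref{ap2} pass to the limit. Finally, $u=S^{-1}v$ belongs to $C([0,T];\HH^s)$.

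\subsection{Continuity of the solution map}
Proposition \ref{diff} and \eqref{ap2} now hold for all data in $\HH^s$. Therefore \eqref{cauchy} holds for any sequence of data converging in $\HH^s$, and also with $(u_0^l,v^l)$ replaced by the limiting datum and its solution. Letting $k\to\infty$ and then $N\to\infty$ completes the proof. \qed

\section{Proof of Theorem \ref{break}}

As in \cite{Hur,SW}, we combine a Riccati equation for the slope with a bound on higher derivatives. To avoid differentiating $w$, we conjugate by the linear flow on a sequence of shrinking time intervals.

Since $H>\frac{5\beta}3$, we can fix $\eps\in(0,\frac12)$ and $q$ such that
\[
\frac{2(\nu-1)}3<q<\frac H\beta,\qquad\text{where }\nu=\frac72(1+2\eps).
\]
Note that $q>1$ and $e^\eps<(1-\eps)^{-1}<1+2\eps$. Let $u$ be the smooth solution of Section \ref{sec-loc}. We construct times $t_j$ and numbers $m_j$ such that
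\begin{equation}\label{ind}
-\inf_xu_x(t_j)=\|u_x(t_j)\|_{L^\infty}=m_j,\qquad\|\partial_x^3u(t_j)\|_{L^2}\le m_j^\nu,
\end{equation}
with $t_{j+1}=t_j+\eps/m_j$ and $m_{j+1}\ge e^\eps m_j$. These relations imply $t_j\le2/m_0$. For large $m_0$, \eqref{ind} holds at $t_0=0$.

Assume \eqref{ind} at step $j$, and write $m=m_j$ and $\Lambda=m^q$. Below, $o(1)$ denotes quantities which tend to $0$ as $m\to\infty$, uniformly in all other variables. We work on the largest subinterval of $[t_j,t_j+\eps/m]$ starting at $t_j$ on which $u$ exists and $\|u_x\|_{L^\infty}\le(1+2\eps)m$.

\subsection{Higher derivatives}
Since $S(t)$ is unitary, \eqref{eqv} gives the same identity as for Burgers' equation,
\[
\frac d{dt}\int(\partial_x^3u)^2dx=-7\int u_x(\partial_x^3u)^2dx .
\]
It follows that
\begin{equation}\label{H3}
\|\partial_x^3u(t)\|_{L^2}\le(e^\eps m)^\nu .
\end{equation}
For $0<h\le1$ we have $\|u_{xx}\|_{L^\infty}\lesssim h^{-1}\|u_x\|_{L^\infty}+h^{1/2}\|\partial_x^3u\|_{L^2}$. The choice $h=m^{-2(\nu-1)/3}$ gives
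\begin{equation}\label{uxx}
\Lambda^{-1}\|u_{xx}\|_{L^\infty}=o(m).
\end{equation}

\subsection{The Riccati equation}
Let $\varphi\in C_c^\infty(\R)$ be real and even, with $\varphi(0)=1$, and let $\tilde w=w(t)-w(t_j)$. Let $k=k(t,y)$, $y\in\R$, be the convolution kernel of the multiplier $\varphi(\xi/\Lambda)e^{i\tilde w\omega(\xi)}$. It is real. Write $k=k_0+k_1$, where $k_0$ is the kernel of $\varphi(\xi/\Lambda)$.

We have $|\tilde w|\Lambda^\beta\lesssim m^{q\beta-H}=o(1)$. Decompose the symbol of $k_1$ into smooth dyadic pieces supported in $|\xi|\sim N$, where $N\in2^{\mathbb Z}$ and $N\lesssim\Lambda$. The derivatives of order $l\le3$ of such a piece are $O(|\tilde w|N^{\beta-l})$. Its contribution to $|k_1|+|y\partial_yk_1|$ is therefore $O(|\tilde w|N^{\beta+1}\jb{Ny}^{-2})$. Summing in $N$, we obtain
\begin{equation}\label{k1}
\int\bigl(|k_1|+|y\partial_yk_1|\bigr)\jb{\Lambda y}^{\beta/2}dy\lesssim|\tilde w|\Lambda^\beta=o(1).
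\end{equation}

The function $k*u=\varphi(D/\Lambda)S(t_j)^{-1}v$ is $C^1$ in time, with derivative $-k*(uu_x)$. Hence $P=k*u_x$ satisfies
\[
(\partial_t+u\partial_x)P(x)=\int\partial_yk(y)\bigl(u(x)-u(x-y)\bigr)u_x(x-y)\,dy .
\]
By \eqref{k1}, the contribution of $k_1$ is $o(m^2)$. Since $\int y\partial_yk_0\,dy=-1$, Taylor's formula and \eqref{uxx} show that the contribution of $k_0$ is $-u_x(x)^2+o(m^2)$. In the same way, $P=u_x+o(m)$. Thus
\[
(\partial_t+u\partial_x)P=-P^2+o(m^2).
\]
Let $X(t)$ be a trajectory of $u$, and set $\tau=m(t-t_j)\in[0,\eps]$ and $Q=u_x(t_j,X(t_j))/m\in[-1,1]$. By Gronwall's lemma,
\begin{equation}\label{ric}
\frac{u_x(t,X(t))}m=\frac Q{1+\tau Q}+o(1).
\end{equation}
The fraction on the right increases from $-(1-\tau)^{-1}$ to $(1+\tau)^{-1}$ as $Q$ runs over $[-1,1]$.

If $m_0$ is large, \eqref{ric} strictly improves the assumed bound on $\|u_x\|_{L^\infty}$. By \eqref{H3} and the continuation criterion, our interval is all of $[t_j,t_{j+1}]$. Moreover, $\inf Q=-1$. So the first part of \eqref{ind} holds at $t_{j+1}$, with
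\[
m_{j+1}=\bigl((1-\eps)^{-1}+o(1)\bigr)m\ge e^\eps m,
\]
and the second part follows from \eqref{H3}. This completes the induction. Finally, \eqref{ric} gives $\inf_xu_x\le-m_j/2$ on $[t_j,t_{j+1}]$. Hence the lifespan is $T^*=\lim t_j\le2/m_0$, and $\inf_xu_x\to-\infty$ as $t\to T^*$.

\subsection{Boundedness of the solution}
Let $U_j$ be the supremum of $1+\|u(t)\|_{L^\infty}$ over $[t_j,t_{j+1}]$. On this interval, $|u(x)-u(x-y)|\lesssim(m|y|)^{\beta/2}U_j$. We have $\int k\,dy=1$ and, by \eqref{k1}, $\int|y|^{\beta/2}|k|\,dy\lesssim\Lambda^{-\beta/2}$. Since
\[
(\partial_t+u\partial_x)(k*u)(x)=\int k(y)\bigl(u(x)-u(x-y)\bigr)u_x(x-y)\,dy,
\]
we deduce that
\[
\|k*u-u\|_{L^\infty}+m^{-1}\|(\partial_t+u\partial_x)(k*u)\|_{L^\infty}\lesssim(m/\Lambda)^{\beta/2}U_j .
\]
Integration along trajectories gives $U_j\le U_{j-1}+Cm_j^{-(q-1)\beta/2}U_j$ for $j\ge1$. As $m_j$ grows at least geometrically, the sequence $(U_j)$ is bounded. \qed

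\end{document}
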